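# Random regular graphs have simple spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d\ge3$, the adjacency matrix of a uniformly random $d$-regular graph on $n$ vertices has no repeated eigenvalue, with probability tending to one. Moreover, all gaps in the bulk of the spectrum are at least $n^{-3/2-o(1)}$. The proof counts approximate eigenvectors at resolution $n^{-1/3}$, and then applies switchings that nearly preserve two eigenvectors.

## 1. Introduction

Fix $d\ge 3$. Let $A$ be the adjacency matrix of a uniformly random simple $d$-regular graph on $n$ vertices, with $dn$ even. "Whp" means with probability tending to one.

**Theorem 1.** *Whp all eigenvalues of $A$ are simple.*

**Theorem 2.** *Let $I\subset(-2\sqrt{d-1},2\sqrt{d-1})$ be a compact interval and let $\delta>0$. Whp any two eigenvalues in $I$, counted with multiplicity, differ by at least $n^{-3/2-\delta}$.*

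The exponent $3/2$ is that of the smallest gap of the GOE [FTW]. We do not prove a matching upper bound.

**Previous work.** Tao and Vu [TV] proved Babai's conjecture that $G(n,1/2)$ has simple spectrum. Luh and Vu [LV] and Lopatto and Luh [LL] treated sparser graphs. These proofs need independent entries and growing degree. For Erdős–Rényi graphs of bounded average degree the statement is false.

For random regular graphs of fixed degree, the following was known whp.

- Zero is not an eigenvalue (Huang [Hu], Mészáros [Me]).
- All multiplicities are $n^{o(1)}$, and any fixed number of extreme eigenvalues are simple (Huang–Yau [HY], Huang–McKenzie–Yau [HMY]).
- All but $o(n)$ eigenvalues are simple. This follows from the recent proofs of bulk universality by OpenAI [O] and He–Huang–Wang [HHW].

To my knowledge these were the best results, and Theorem 1 was open for every fixed $d\ge3$. Universality shows that a given gap vanishes with probability $o(1)$, whereas a union bound needs $o(1/n)$.

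**Method.** Nguyen and Pan [NP], following [Hu], count kernel vectors of a random regular digraph modulo a growing prime $p$, grouping them by the frequencies of their values. A Kneser-type inverse theorem lets them raise $p$ from $n^{1/4}$ to $n^{1/3-o(1)}$. Section 3 makes a similar count for real approximate eigenvectors, with rounding at mesh $n^{-1/3}$ in place of reduction modulo $p$.

Passing the exponent $1/4$ is what our problem needs. Two eigenvectors attach a point of $\mathbb R^4$ to each edge. Switching two edges whose points are $\eta$-close moves the two eigenvalues by about $\eta^2/n$. Sections 4 and 5 use such switches to show that a gap is below $\eta^2/n$ with probability at most about $\eta^4$. The union bound therefore needs $\eta\ll n^{-1/4}$.

Several ideas are borrowed. The entropy approach to eigenvectors is due to Backhausz and Szegedy [BS]. A quantitative version, with the same Gaussian noise as ours, gives fourth-moment estimates in [HHW]. Our martingale stability argument is in the spirit of Eldan and Mikulincer [EM]. He and Huang [HH] use growth of determinants along switchings to count small singular values, and use switchings to remove them; compare Lemmas 10 and 11.

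## 2. Setting and cited results

Fix $I$. All estimates are uniform in $\lambda\in I$, and $X=A-\lambda$. We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm, and $f\prec g$ for $|f|\le n^{o(1)}g$.

Let $\Omega$ be the set of pairs $(H,M)$, where $H$ is a directed Hamilton cycle on $[n]$, $M$ is a pairing of the half-edges $[n]\times\{2,\dots,d-1\}$, and their union is a simple graph. The $N=(d-2)n/2$ edges of $M$ are called *free*. Vertex $i$ has predecessor $i_1$, free neighbours $i_2,\dots,i_{d-1}$ and successor $i_d$. From now on $\mathbb P$ is uniform on $\Omega$. We use three known results.

**(A) Contiguity** (Robinson–Wormald, Frieze–Jerrum–Molloy–Robinson–Wormald, Janson; see [W, §4]). We have $|\Omega|\asymp(n-1)!\,(2N-1)!!$. A graph property holds whp in $\Omega$ if and only if it holds whp for the uniform $d$-regular graph.

**(B) Rigidity and edge universality** [HMY, Theorems 1.1, 1.2]. Whp every eigenvalue except the largest is within $n^{-1/2}$ of the corresponding quantile of the Kesten–McKay density $\varrho$. Any fixed number of extreme nontrivial eigenvalues, centred at $\pm2\sqrt{d-1}$ and rescaled, have the same limit law as for the GOE.

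**(C) Local law** ([HY]; see also [HMY, §2]). Let $g_j(z)$ be the Green function of the $d$-regular tree at distance $j$. There is $r_n\asymp\log n$, with $d^{r_n}\le\sqrt n$, such that whp the following holds. All but $O(\sqrt n)$ *exceptional* vertices have tree neighbourhoods of radius $2r_n$. For each fixed $\omega>0$ there is $b_0>0$ such that, for $\operatorname{Re}z\in I$ and $n^{-1+\omega}\le\operatorname{Im}z\le1$, all entries of $(A-z)^{-1}$ are $O(1)$, and
$$(A-z)^{-1}_{uv}=g_{\operatorname{dist}(u,v)}(z)+O(n^{-b_0})$$
whenever $u$ is not exceptional or $\operatorname{dist}(u,v)>r_n$.

Call a graph *good* if it satisfies rigidity and (C).

The function $g_j$ decays exponentially in $j$. With $\rho=\lambda/d$, we have $\operatorname{Im}g_j(\lambda+i0)=\pi\varrho(\lambda)\phi_j$, where
$$\phi_0=1,\qquad \phi_1=\rho,\qquad (d-1)\phi_{j+1}=\lambda\phi_j-\phi_{j-1}.$$
These are the covariances of a second-order autoregression with innovation variance $(1-\rho^2)(1-(d-1)^{-2})>0$. Its inverse covariance matrix is banded with bounded entries. Hence, in any dimension,
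$$(\phi_{|i-j|})_{i,j}\succeq c. \tag{1}$$

Let $\gamma$ be the law of the *Gaussian star* $(x,y_1,\dots,y_d)\in(\mathbb R^k)^{d+1}$. Its $k$ coordinates are independent and centred, each with covariance $\phi_{\rm dist}$ on a vertex and its neighbours. Thus $\sum y_j=\lambda x$. Put $w=(y_2,\dots,y_{d-1})$. We also write $\gamma$ for marginal and conditional densities of $(x,y_1,w)$, and call $(x,y_1)$ a *Gaussian edge*.

For a law of $(x,y_1,w)$ symmetric in the entries of $w$, define
$$\Sigma=\mathsf H(w\mid x,y_1)-\tfrac{d-2}2\,\mathsf H(x,y_2),$$
where $\mathsf H$ is Shannon or differential entropy. The differential version is scale invariant. Computing the Gaussian determinants gives $\Sigma(\gamma)=-k\mathcal L$, where
$$\mathcal L=\tfrac{d-1}2\log(d-1)-\tfrac{d-2}4\log(d^2-\lambda^2)=\int\log|t-\lambda|\,\varrho(t)\,dt .$$

## 3. Counting approximate eigenvectors

A *$(k,c)$-frame* is a matrix $F\in\mathbb R^{n\times k}$ with
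$$F^TF=n\,\mathrm{Id},\qquad \max_i|F(i)|\le n^c,\qquad |XF|\le n^c .$$
For an oriented edge $e=(u,v)$, let $F_e$ be the $2\times k$ matrix with rows $F(u),F(v)$. The *star* of $F$ is $(F(i),F(i_1),\dots,F(i_d))$, with $i$ uniform and the free neighbours randomly ordered. "Almost every good graph" allows exceptions of probability $O(e^{-\sqrt n})$.

**Proposition 3.** *For each $k$ there is $c_1>0$ such that, for almost every good graph, the star of every $(k,c_1)$-frame is within Wasserstein distance $W_2\le n^{-c_1}$ of $\gamma$.*

**Proposition 4.** *For each $k\ge2$ there is $c_2>0$ with the following property. Let $\mathcal P$ be a set of $N$-tuples that has probability at least $1/2$ for $N$ independent Gaussian edges. For almost every good graph and every $(k,c_2)$-frame $F$, there are $(z_i)\in\mathcal P$ and an ordering and orientation $(e_i)$ of the free edges such that, for all but $n^{1-c_2}$ indices $i$, the matrix $F_{e_i}-z_i$ has norm at most $n^{-3/10}$ in its first two columns and at most $n^{-c_2}$ in the others.*

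### 3.1 The counting lemma

Fix $0<b<1/10$ and put $\tau=n^{-b}$. Choose meshes $m_1,\dots,m_k\ge n^{-1/3}$ and a common multiple $\sigma$. Let $[\,\cdot\,]$ denote rounding down to $\Lambda=\prod m_j\mathbb Z$. Let $\bar x$ be the cube of the grid $\sigma\mathbb Z^k$ containing $x$. Put $\nu_j=m_jn^b$.

Let $F$ be a $(k,c)$-frame of a good graph, with $c<1/6$. Let $\xi$ have independent centred Gaussian columns with covariances
$$\nu_j^2(X^2+\tau^2)^{-1}=\nu_j^2\tau^{-1}\operatorname{Im}(X-i\tau)^{-1}.$$
Define the random labelling $\ell=[F+\xi]$. By (C), whp the entries of column $j$ of $\xi$ are at most $\nu_j\tau^{-1/2}\log n$. We consider only labellings arising this way.

A vertex $i$ has

- *residual* $r_i=\sum_j\ell(i_j)-[\lambda\ell(i)]\in\Lambda$,
- *type* $(\ell(i),\bar\ell(i_1),\dots,\bar\ell(i_{d-1}))$,
- *class* $(\ell(i),\bar\ell(i_1))$.

Assume there are at most $n^{0.8}$ possible types. The *profile* $\pi$ is the empirical law of the types $(x,\bar y_1,\bar w)$. Let $\pi^s$ be the induced law of $(\bar x,\bar y_1,\bar w)$, symmetrised in the entries of $\bar w$. Put
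$$\mathcal D(\pi)=\mathsf H_{\pi^s}(\bar w\mid\bar x,\bar y_1)-\mathsf H_\pi(\bar w\mid x,\bar y_1).$$
This is the mean relative entropy of $\pi(\cdot\mid x,\bar y_1)$ with respect to $\pi^s(\cdot\mid\bar x,\bar y_1)$, so it is nonnegative.

The *code* of a labelled graph consists of the types, the pairing $M$, the residuals, the predecessor of vertex 1, and a *queue* for each class. The queue lists the class in the order in which the cycle visits it after leaving vertex 1.

The code determines the labelled graph. At a vertex whose predecessor is known, the residual gives the label of the successor, hence its class. The successor is the first unused vertex of that queue.

Let $\mathbf R_\pi$ be the law of the following random code. The types are uniform with profile $\pi$. The pairing is uniform among those consistent with the types. The queues and the predecessor of 1 are uniform. The residuals are independent with law $g(r)\propto\exp(-\sum_j r_j^2/2\nu_j^2)$ on $\Lambda$.

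**Lemma 5.** *Take a set of good graphs of probability at least $e^{-\sqrt n}$. For each, choose a frame and a set of labellings of probability at least $1/2$. Then some subset $\mathcal T$ of these labelled graphs has a common profile $\pi$, and the uniform measure $\mathbf Q$ on its codes satisfies*
$$\mathbf Q\le\exp\Big(n\big(\Sigma(\pi^s)+k\mathcal L-\mathcal D(\pi)+O(n^{-b})\big)\Big)\,\mathbf R_\pi .$$
*The same holds for $\mathcal T$ with all cycles reversed, with another common profile.*

*Proof.* Rigidity gives $\log|\det(X-i\tau)|\le n\mathcal L+O(n^{1-b})$. So whp the density of $\xi$, evaluated at $\xi$, is at most $\prod_j(2\pi e\nu_j^2)^{-n/2}e^{kn\mathcal L+O(n^{1-b})}$. Column $j$ of $X\xi$ has covariance at most $\nu_j^2$. So whp column $j$ of the residuals has norm at most $\nu_j\sqrt n\,(1+O(n^{-b}))$.

Put $\mathcal V=\prod_j(\sqrt{2\pi e}\,\nu_j/m_j)^n$. Each graph therefore has at least $\mathcal Ve^{-kn\mathcal L-O(n^{1-b})}$ chosen labellings obeying the residual bound. There are $\exp(O(n^{0.8}\log n))$ profiles. Fixing the profile in both directions gives
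$$|\mathcal T|\ge n!\,(2N-1)!!\,\mathcal V\,e^{-kn\mathcal L-O(n^{1-b})}.$$

By Stirling's formula, up to factors $e^{O(n^{1-b})}$:

- there are $e^{n\mathsf H_\pi(x,\bar y_1,\bar w)}$ assignments of types;
- there are $(2N-1)!!\,e^{-N\mathsf H_{\pi^s}(\bar x,\bar y_2)}$ consistent pairings;
- there are $n!\,e^{-n\mathsf H_\pi(x,\bar y_1)}$ systems of queues;
- each of our residual vectors has probability at least $1/\mathcal V$.

Multiplying gives the required lower bound on $|\mathcal T|\,\mathbf R_\pi(\text{code})$. ∎

### 3.2 Proof of Proposition 3

Choose constants $0<c\ll b'\ll b\ll1$, with $b$ below the exponent $b_0$ of (C) for $\omega=1/2$. Put $T=n^{b'}$. Let $S$ be the star of a $(k,c)$-frame, and let $S_\gamma$ be an independent Gaussian star.

**Step 1: an entropy inequality.** Take all $m_j=\sigma$, chosen so that $\nu_j^2=\tau/(\pi\varrho(\lambda)T)$. There are at most $n^{1/10}$ types. By (C), the mean of $\pi^s$ over $\xi$ is within total variation $O(\tau)$ of the discretised law of $S+S_\gamma/\sqrt T$.

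The absolute entries of the covariance of $\xi$ sum to $O(n^{3/2}/(T\tau))$. By the Gaussian maximal correlation inequality, the frequency of each type among nonexceptional vertices has variance $O(n^{-1/2}/\tau)$. So whp $\pi^s$ itself is within $O(\tau)$ of the discretised law.

The logarithm of the density of $S+S_\gamma/\sqrt T$ has gradient $O(T(|z|+n^c))$ at $z$. Discretising therefore changes $\Sigma$ by $O(\sigma Tn^c)$. Thus whp
$$\Sigma(\pi^s)=\Sigma(S+S_\gamma/\sqrt T)+O(\tau\log n).$$
The exponent in Lemma 5 cannot be negative, since both measures have mass one. Hence, for almost every good graph and all its frames,
$$\Sigma(S+S_\gamma/\sqrt T)+k\mathcal L\ge-n^{-b/2}. \tag{2}$$

**Step 2: the deficit.** Change $y_d$ so that $\sum y_j=\lambda x$ exactly. This moves $S$ by at most $n^{c-1/2}$ in $L^2$.

Identify the space of such stars with $\mathbb R^d\otimes\mathbb R^k$ so that $\gamma$ is standard, and suppress the factor $\mathbb R^k$. Then $x=\langle S,e\rangle$ and $y_j=\langle S,\rho e+\rho'u_j\rangle$. Here $\rho'=\sqrt{1-\rho^2}$, $e$ is a unit vector, and the unit vectors $u_j$ form a regular simplex in $e^\perp$.

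Let $P_j$ be the projection onto $E_j=\operatorname{span}(e,u_j)$. In the basis $(e,u_j)$ put
$$O=\begin{pmatrix}\rho&\rho'\\ \rho'&-\rho\end{pmatrix},\qquad 
\Xi=\frac12\mathrm{Id}+\frac{d-2}{2d\rho'}\begin{pmatrix}-\rho'&\rho\\ \rho&\rho'\end{pmatrix}.$$
The reflection $O$ exchanges $x$ and $y_j$. Direct calculation gives
$$\Xi+O\Xi O=\mathrm{Id},\qquad \sum_jP_j^T\Xi P_j=\mathrm{Id}.$$
The eigenvalues $\frac12\pm\frac{d-2}{2d\rho'}$ of $\Xi$ are positive, because $\lambda^2<4(d-1)$.

Reversing edges shows that $O$ preserves the law of $P_jS$ for $1<j<d$, and exchanges the laws of $P_1S$ and $P_dS$. The last statement holds up to the change in $y_d$. We use it only for expectations of polynomials in conditional moments given Gaussian observations. Coupling the observations shows that these change by $(Tn^c)^{O(1)}n^{-1/2}$, which is negligible below.

Observe $Z_t=tS+B_t$, where $B$ is a standard Brownian motion. Let $a_t,\Gamma_t,\Psi_t$ be the first three cumulants of $S$ given $Z_t$. Let $a^j_t,\Gamma^j_t,\Psi^j_t$ be those of $P_jS$ given $P_jZ_t$.

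By Duncan's formula, the mutual information of $S$ and $Z_T$ is $\frac12\int_0^T\mathbb E|S-a_t|^2dt$, and likewise for each edge. The left side of (2) is the information of the star minus half the sum of the informations of its edges. Writing $|v|_\Xi^2=v^T\Xi v$, we have
$$\mathbb E|S-a|^2=\sum_j\mathbb E|P_jS-a^j|_\Xi^2-\sum_j\mathbb E|P_ja-a^j|_\Xi^2 .$$
By reversal symmetry the first sum equals $\frac12\sum_j\mathbb E|P_jS-a^j|^2$. So (2) gives
$$\int_0^T\mathbb E|P_ja_t-a_t^j|^2dt=O(n^{-b/2}). \tag{3}$$

**Step 3: stability.** Write $\approx$ for an error at most $(Tn^c)^Cn^{-b/C}$ in $L^2(dt\times d\mathbb P)$. The filtering equations are
$$da=\Gamma\,dW,\qquad d\Gamma=\Psi[dW]-\Gamma^2dt,$$
where $W$ is a Brownian motion. The same equations hold for edge $j$, with $dW^j=P_jdW+(P_ja-a^j)dt$.

Suppose an Itô process and its drift are bounded by $(Tn^c)^C$, and the process is $\approx0$ on $[0,T']$. Then its diffusion coefficient is $\approx0$ on $[0,T'-1]$. To see this, apply Itô's formula to its square, up to a time in $[T'-1,T']$ where its second moment is small.

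Applying this twice to (3) gives, on $[0,T-2]$,
$$P_j\Gamma\approx\Gamma^jP_j,\qquad \Psi(p,q,v)\approx\Psi^j(p,P_jq,P_jv)\quad(p\in E_j). \tag{4}$$

A matrix commuting with every $P_j$ preserves $\mathbb Re$ and has every $u_j$ as an eigenvector. It is therefore scalar on $e^\perp$.

Now let $\Psi$ be a symmetric tensor with $\Psi(E_j,E_j^\perp,\cdot)=0$ for all $j$. By the previous remark, $\Psi(e,e^\perp,\cdot)=0$, and $\Psi(\cdot,\cdot,v)$ is scalar on $e^\perp$ for each $v$ and each choice of the suppressed indices. For $v\in e^\perp$, choose a unit $p\in e^\perp$ orthogonal to $v$, using $d\ge3$. Then $\Psi(p,p,v)=\Psi(p,v,p)=0$. So only the $(e,e,e)$ component survives.

By linearity and (4), the same holds approximately for our $\Psi$, and hence for each $\Psi^j$. By reversal symmetry, $\Psi^j$ is also approximately supported on $(Oe,Oe,Oe)$. Since $Oe\ne\pm e$, we get $\Psi^j\approx0$, and then $\Psi\approx0$.

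Put $\Gamma_t^*=\Gamma_0(1+t\Gamma_0)^{-1}$. Since $\Gamma$ and $\Gamma^*$ are positive semidefinite, the drift of $|\Gamma-\Gamma^*|^2$ is at most $|\Psi|^2$. Thus $\Gamma\approx\Gamma^*$, and by (4), $\Gamma_0$ approximately commutes with every $P_j$.

We have $\mathbb ES\approx0$, because $\mathbf 1^TXF=(d-\lambda)\mathbf 1^TF$. Both $x$ and $y_1$ have second moment matrix $\mathrm{Id}$. Hence $\Gamma_0\approx\mathrm{Id}$, so
$$a_{T-2}\approx\int_0^{T-2}\frac{dW_t}{1+t},\qquad \mathbb E|S-a_{T-2}|^2=O(1/T).$$
It follows that $W_2(S,\gamma)=O(T^{-1/2})$. ∎

### 3.3 Proof of Proposition 4

Here $\epsilon$ denotes a quantity $O(n^{-a})$, where $a=a(d,I,k)>0$ may change from line to line. Take
$$b=\tfrac1{100k},\qquad m_1=m_2\asymp n^{-1/3},\qquad m_j\asymp n^{-1/(10k)}\quad(j\ge3).$$
Let $\sigma$ be of order $n^{-a_0}$, and let all meshes be powers of two. If $a_0>0$ and the frame exponent are small enough, there are at most $n^{0.8}$ types. By Proposition 3, $\pi^s$ is then within $\epsilon$ of the discretised Gaussian law. Also $\ell$ differs from $F$ by $O(m_jn^{2b})$ in column $j$, which is within the claimed precision.

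Suppose the graphs that satisfy Proposition 3 but have a frame violating Proposition 4 have probability at least $e^{-\sqrt n}$. Apply Lemma 5 to these frames. Since $|\Sigma(\pi^s)+k\mathcal L|\le\epsilon$, we get
$$\mathcal D(\pi)\le\epsilon,\qquad \mathbf Q\le e^{\epsilon n}\mathbf R_\pi . \tag{5}$$

For $v\in\Lambda$, consider the oriented free edges whose endpoint labels lie in the cubes $(\bar v,\bar x)$. Let $h(v\mid\bar x)$ be the proportion of them with first label $v$. Thus $h(\cdot\mid\bar x)$ has mass one on each cube; take it uniform there if no such edge exists. The function $h$ is determined by $\pi$ and is unchanged by reversing the cycle. Put
$$\mathcal K(w\mid x,\bar y)=\pi(\bar w\mid x,\bar y)\prod_jh(w_j\mid\bar x).$$

Sample from $\mathbf Q$ and choose a uniform vertex. Let $x,y,w$ be the labels of the vertex, its predecessor and its free neighbours, and let $r$ be its residual. Let $P(x,y)$ be the law of $(x,y)$.

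**Step 1: independence.** We claim that, up to $\epsilon$ in $\ell^1$,
$$\operatorname{Law}(x,y,w,r)=P(x,y)\,\mathcal K(w\mid x,\bar y)\,g(r). \tag{6}$$
Let $\psi$ be the sign of the difference of the two sides, minus its average over $(w,r)\sim\mathcal K\otimes g$. We must show that the $\mathbf Q$-mean of $\psi$ is at most $\epsilon$.

Take a random code and condition on the types. For a vertex $i$ of class $(x,\bar y)$ and a label $y\in\bar y$, put $\psi_i(y)=\psi(x,y,w_i,r_i)$, where $w_i$ lists the labels of its free neighbours. Cut each queue into blocks of length $B=\lfloor n^{1/10}\rfloor$, the last possibly shorter. Let
$$Z=\sum_i\max_y\big|\text{average of }\psi_j(y)\text{ over }j\text{ from }i\text{ to the end of its block}\big|.$$

Expose the vertices in $l\le B$ given positions of a queue one at a time, with their partners and residuals. This is sampling without replacement, from the class and from the sets of half-edges with a given pair of cubes. A set of size $m$ causes a total variation error $O(B/m)$, and is sampled with total weight $O(m)$ in $Z$. These errors contribute $O(Bn^{0.8})$ to $\mathbb EZ$. Apart from them, Azuma's inequality and a union bound over $y$ bound the expected term by $O(\sqrt{\log n/l})$. Hence $\mathbb EZ\le n^{1-1/30}$.

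A transposition in a queue, an exchange of partners in the pairing, or a change of one residual alters $Z$ by $O(\log n)$. So for $u\ge2n^{-1/30}$, Azuma's inequality gives
$$\mathbf R_\pi(Z>un)\le\exp(-cu^2n/\log^2n).$$

Now condition on everything except the orders within blocks, and decode, stopping if the required queue is empty. Each new vertex is uniform among the unused vertices of its block, and its predecessor's label is known beforehand. So the sum of $\psi$ along the walk is at most $Z$ plus a martingale with bounded increments. Azuma's inequality and (5) prove (6).

**Step 2: a Kneser-type argument.** We show that $h$ is nearly uniform on cubes. The idea is that a translation which approximately preserves the label distribution in a weak sense must preserve it almost exactly.

By (5) and Pinsker's inequality, we may replace $\pi(\bar w\mid x,\bar y)$ in (6) by $\sigma^{k(d-2)}\gamma(w\mid x,y)$. Taking a marginal gives, up to $\epsilon$ in $\ell^1(v,\bar x)$,
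$$\pi^s(\bar v,\bar x)\,h(v\mid\bar x)=\sigma^k\sum_yP(v,y)\,\gamma(y_2=x\mid v,y). \tag{7}$$
Here $\pi^s(\cdot,\cdot)$ is the free-edge marginal, and $x$ is any point of $\bar x$.

Let $R=\sqrt{a\log n}$, with $a$ so small that the errors so far, and their square roots, remain polynomially small after multiplication by $e^{CR^2}$. Put $p(x,y)=P(x,y)/\gamma(x,y)$. Let $\mu_x$ be the image under $t=[\lambda x]+r-\sum w_j$ of the measure
$$g(r)\prod_j\sigma^kh(w_j\mid\bar x),\qquad |w_j|\le2R,\quad |r|\le n^{-b}.$$

Formula (6) also holds for the reversed cycle, and $y_1+y_d=t$. In the present range $\gamma(x,y_1,w)=(1+O(\epsilon))\gamma(x,y_d,w)$. Comparing the two formulas gives
$$\sum_{|x|\le R,\ |y|\le2R}\ \sum_t|p(y,x)-p(x,t-y)|\,\mu_x(t)\le\epsilon .$$

For $v\in\Lambda$ with $|v|\le1$, define
$$f_x(v)=\sum_{|y|\le R}|p(y+v,x)-p(y,x)|,\qquad o_x(v)=\sum_t\min\big(\mu_x(t),\mu_x(t+v)\big),$$
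and $f(v)=\sum_{|x|\le R}f_x(v)$. Using the previous bound at $t$ and at $t+v$ gives
$$\sum_{|x|\le R}o_x(v)f_x(v)\le\epsilon. \tag{8}$$
This remains true if the sum defining $f_x$ extends to $|y|\le R+1$.

If $u$ is a single mesh step, the smoothness of $g$ gives $o_x(u)\ge1/2$. Hence
$$|f(v+u)-f(v)|\le\epsilon. \tag{9}$$

Put $m(y)=\sum_{|x|\le R}p(y,x)$. Since $\gamma$ is bounded, $\sum_{|y|\le R}m(y)\ge c_*$ for a constant $c_*>0$. By (7) and Markov's inequality,
$$\sigma^kh(\cdot\mid\bar x)\ge e^{-CR^2}m\quad\text{on the ball of radius }2R,$$
up to $\epsilon$ in $\ell^1$. This holds for all cubes $\bar x$ meeting the ball of radius $R$, except for cubes of total volume $\epsilon$. Those cubes contribute at most $\epsilon$ to $f$. For the others, translating one entry of $w$ gives
$$o_x(v)\ge e^{-CR^2}\sum_{|y|\le R}\min\big(m(y),m(y+v)\big)-\epsilon\ \ge\ e^{-CR^2}\big(c_*-f(v)\big)-\epsilon .$$

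By (8), $f(v)\le c_*/2$ therefore implies $f(v)\le\epsilon$. Start from $f(0)=0$ and use (9) along a lattice path. The implication resets the error at each step, so $f(v)\le\epsilon$ for all $|v|\le1$.

The mass of $P$ outside these balls is also $\epsilon$. Averaging over $|v|=O(\sigma)$ shows that $P$ is within $\epsilon$ of being constant on cubes in its first variable. By (7), so is $\pi^sh$. Hence
$$\nu(x,y)=\pi^s(\bar x,\bar y)\,h(x\mid\bar y)\,h(y\mid\bar x)$$
is within total variation $\epsilon$ of the law of a Gaussian edge rounded to $\Lambda$.

**Step 3: the free edges.** Under $\mathbf R_\pi$, list the label pairs of the free edges in random order and orientation. The list is uniform among those with the prescribed number of half-edges of each kind $(x,\bar y)$. This is also the law of $N$ independent samples from $\nu$ conditioned on those numbers. By Stirling's formula, the conditioning event has probability $\exp(-O(n^{0.8}\log n))$.

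Couple the independent samples with rounded Gaussian edges, and apply concentration in Hamming distance to $\mathcal P$. For $u\ge C\epsilon$, the list agrees in all but $un$ places with the rounding of a member of $\mathcal P$, except with $\mathbf R_\pi$-probability $\exp(n^{0.9}-cu^2n)$.

By (5), for a suitable polynomially small $u$, some member of $\mathcal T$ has this property. If $c_2$ is small, this contradicts the choice of its frame. ∎

## 4. Switches

A *switch* $q=(e,e')$ is a pair of oriented free edges $e=(u,v)$ and $e'=(u',v')$. It is *valid* if the four vertices are distinct and $uv'$, $u'v$ are not edges. Performing it replaces $e,e'$ by $(u,v'),(u',v)$, which form the *reverse* switch. It adds $R_qJR_q^T$ to $A$, where
$$R_q=[\,\mathbf e_u-\mathbf e_{u'},\ \mathbf e_v-\mathbf e_{v'}\,],\qquad J=-\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
Note that $R_q^TF=F_e-F_{e'}$. For several switches, $R$ is the concatenation of the $R_q$ and $J$ is block diagonal. Always $J^2=\mathrm{Id}$.

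### 4.1 Close pairs

Let $\beta>0$ be a small constant and put $\Delta_\eta=n^{1+5\beta}\eta^4$. Given $V\in\mathbb R^{n\times2}$, call an oriented free edge $e$ *light* at scale $\eta$ if at most $\Delta_\eta$ such edges $e'$ have $|V_e-V_{e'}|\le\eta$. Call it *very light* if at most $\Delta_\eta/100$ do. Let $\mathcal S(V,\eta)$ be the set of valid switches $q$ with both edges light and $|R_q^TV|\le\eta$.

**Lemma 6.** *There is $\beta>0$ such that the following holds for almost every good graph, and for all graphs obtained from it by $O(1)$ switches. Let $2\le k\le4$, let $(V,U)$ be a $(k,\beta)$-frame, and let $n^{-1/4-\beta}\le\eta\le1$. Let $q$ be uniform in $\mathcal S(V,\eta)$.*

1. *All but $n^{1-10\beta}$ oriented free edges are very light, and $|\mathcal S(V,\eta)|\asymp n^2\eta^4$.*
2. *The law of $R_q^TU$ is within Prokhorov distance $n^{-\beta}$ of that of the difference of two independent Gaussian edges.*
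3. *With probability at least $1/2$, $\sigma_{\min}(R_q^TV)\ge c\eta$.*

*Proof.* A bounded number of switches changes $O(1)$ edges and changes $|XF|$ by $O(\max|F(i)|)$. So Propositions 3 and 4 persist with smaller constants. Take $\beta\ll c_1,c_2$.

Consider $N$ independent Gaussian edges and their reversals. Whp every ball of radius $3\eta$ in the $V$-coordinates contains at most $(1+n\eta^4)\log^2n\le\Delta_\eta/200$ of them, for all $\eta$ in our range.

The number of pairs from distinct edges whose difference lies in a given subset of $\{|V|\le\eta\}$ has variance $O(n^2\eta^4+n^3\eta^8)$. Take $\eta$ in a geometric grid of ratio $1+n^{-1/50}$. Take the subsets given by $U$-boxes of side $n^{-1/50}$ within radius $\log n$, by the condition in part 3, and by no further condition. By Chebyshev's inequality, whp all these counts are within $n^{-1/5}n^2\eta^4$ of their means. Let $\mathcal P$ be the set of tuples with these properties, and apply Proposition 4.

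There are $O(n^{1-c_2})$ unmatched edges. A matched edge that is not very light is $\eta$-close to at least $\Delta_\eta/200$ unmatched edges. Each edge is $\eta$-close to at most $\Delta_\eta/200$ matched edges. So $O(n^{1-c_2})$ edges are not very light.

Unmatched and non-light edges thus change the pair counts by $O(n^{1-c_2}\Delta_\eta)$. The displacement $n^{-3/10}$ is at most $n^{-1/25}\eta$. Both errors are negligible.

Finally, there are $O(n)$ invalid switches, which is negligible if $\eta\ge n^{-1/5}$. For smaller $\eta$, an invalid close pair with $e\ne e'$ gives two distinct vertices of one star whose $V$-values are $\eta$-close. By Proposition 3 there are $O(n^{1-c_1})$ of these, again negligible. ∎

### 4.2 Tame graphs

Let $\mathcal G_\lambda$ be the set of good graphs satisfying Lemma 6, and Proposition 3 for the finitely many $k$ used below.

Consider a set of graphs, each $O(1)$ switches from $\mathcal G_\lambda$. Equip each with $O(\sqrt n)$ exceptional edges and a symmetric relation "near" on vertices. This relation includes equality and adjacency, and each vertex is near $O(\sqrt n)$ others. The set is *tame* if $Y=X$ satisfies the following, uniformly over the set and over $\lambda$.

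**(T)** For each fixed $\omega\in(0,1/2)$, the matrix $\mathsf G=(Y-in^{-1+\omega})^{-1}$ has entries $O(1)$. Its entries between vertices that are not near are $o(1)$. On the four endpoints of two disjoint nonexceptional free edges, $\operatorname{Im}\mathsf G\succeq c$.

Two disjoint edges of a tree lie on a path. So (C) and (1) show that $\mathcal G_\lambda$ is tame. We also use (T) for operators on subspaces, extending resolvents by zero.

Valid switches are *separated* if their edges are nonexceptional and no vertex of one is near a vertex of another. A bounded number of independent uniform switches are separated with probability $1-O(n^{-1/3})$. This is also true for switches drawn from $\mathcal S(V,\eta)$, since each edge occurs in at most $O(\Delta_\eta)$ of them.

Performing $O(1)$ separated switches preserves (T). Indeed, $\operatorname{Im}R^T\mathsf GR\succeq c$, and the new resolvent is
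$$\mathsf G-\mathsf GR\,(J+R^T\mathsf GR)^{-1}R^T\mathsf G. \tag{10}$$
Declare all vertices near the switches to be mutually near, and their edges exceptional. All entries remain $O(1)$, and those involving any other vertex change by $o(1)$.

Property (T) has two consequences. First, $Y$ has $\prec1$ eigenvalues in $[-2/n,2/n]$, and their eigenvectors of norm $\sqrt n$ have entries $\prec1$. Second, let $z\in[-1/n,1/n]$ and $\Gamma\ge1$. Let $G$ be the part of $(Y-z)^{-1}$ coming from eigenvalues at distance at least $1/(n\Gamma)$ from $z$. Then
$$G_{uv}\prec\Gamma,\qquad |G\mathbf e_u|\prec\Gamma\sqrt n. \tag{11}$$
This holds because, as functions of the eigenvalue, $|G-\mathsf G|\le Cn^\omega\Gamma\operatorname{Im}\mathsf G$ and $G^2\le Cn^{1+\omega}\Gamma^2\operatorname{Im}\mathsf G$.

Let $E(s)$ be the event that $X$ has at least two eigenvalues in $[-s/n,s/n]$, where $s\le1$. For a tame graph in $E(s)$, choose $V\in\mathbb R^{n\times2}$ with
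$$V^TV=n\,\mathrm{Id},\qquad XV=V\Theta/n,\qquad \|\Theta\|\le s .$$
The entries of $V$ are $\prec1$, so $X|_{V^\perp}$ satisfies (T). By (10), so does the compression of $A'-\lambda$ to $V^\perp$, whenever $A'$ arises from $A$ by $O(1)$ separated switches.

### 4.3 Anticoncentration

Let $Y$ be such a compression, possibly with $A'=A$. Let $z\in[-1/n,1/n]$, $G=(Y-z)^{-1}$ and $\Gamma=\max(1,\|G\|/n)$. Take $q_1,q_2$ independent and uniform in $\mathcal S(V,\eta)$, with $\eta$ as in Lemma 6. Write
$$S=J+R^TGR=\begin{pmatrix}S_1&Z\\Z^T&S_2\end{pmatrix}.$$
The block $S_i$ depends only on $q_i$. We make no claim about its distribution, and use only the randomness of $Z$. Put $\zeta=\beta/100$.

**Lemma 7.** *Suppose $\Gamma\le n^\zeta$. Colour $\mathcal S(V,\eta)$ with at most $n^\zeta$ colours, and choose a set $\mathcal B_{ij}\subset\mathbb R^{2\times2}$ for each pair of colours. Suppose the $n^{-\zeta}$-neighbourhood of each $\mathcal B_{ij}$ meets each unit ball in volume at most $v$. Then*
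$$\Pr\big(Z\in\mathcal B_{\operatorname{col}(q_1),\operatorname{col}(q_2)}\big)\prec v+n^{-\beta/10}.$$

*Proof.* Let $\mu$ be the law of $Z$ restricted to one pair of colours. Fix a small $\omega>0$, and let $n^\omega\le|\xi|\le n^\zeta$. By Cauchy–Schwarz,
$$|\hat\mu(\xi)|^2\le\mathbb E_{q_1,q_1'}\big|\mathbb E_{q_2}e^{i\langle\xi,D^TR_{q_2}\rangle}\big|,\qquad D=G(R_{q_1}-R_{q_1'}).$$

For every $t\ge1/n$ we have $G^2\succeq\operatorname{Im}(Y-it)^{-1}/(2t)$. If $q_1,q_1'$ are separated, (T) therefore gives $\sigma_{\min}(D)\ge n^{1/2-o(1)}$.

By (11), the entries of $D$ are $\prec\Gamma$. Also $|XD|\prec\Gamma$, since $X$ preserves $V^\perp$ and $A'-A$ has $O(1)$ nonzero entries. Orthonormalising $D$ thus gives a $(4,\beta)$-frame $(V,U)$. By Lemma 6(2), the inner expectation is at most $e^{-n^\omega}+n^{2\zeta-\beta+o(1)}$. Hence $|\hat\mu(\xi)|\le n^{-\beta/4}$.

Choose a Schwartz function $\varphi\ge0$ that is at least 1 on the unit ball and has Fourier support in the unit ball. Put $\varphi_n=n^{4\zeta}\varphi(n^\zeta\,\cdot)$. Then $\mu(\mathcal B_{ij})\le C\int\mu*\varphi_n$, where the integral is over the neighbourhood of $\mathcal B_{ij}$, within a ball of radius $\prec\Gamma$.

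Split $\varphi_n$ smoothly at frequencies of order $n^\omega$. The low-frequency part is bounded by $Cn^{4\omega}(1+|\cdot|)^{-5}$, so it contributes at most $Cn^{4\omega}v$ times the mass of $\mu$. The high-frequency part contributes $\prec n^{8\zeta-\beta/4}$. Sum over the pairs of colours. ∎

**Lemma 8.** *If $\Gamma\le n^{\zeta/100}$, then for each fixed $\omega>0$, whp $|\det S|\ge\Gamma n^{-\omega}$.*

*Proof.* We may assume $\omega$ is small. Colour $q_i$ by $S_i$ rounded to precision $n^{-\zeta/4}$. Perturbations of this size change $\det S$ by at most $n^{-\zeta/5}$.

As a polynomial in $Z$, $\det S$ equals $(\det Z)^2$ plus terms of degree at most two. Its expansion about any $Z_0$ therefore has a cubic or quartic coefficient of size at least $c(1+|Z_0|)$. By the Remez inequality, the set $\{|\det S|\le u(1+|Z|)\}$ meets each unit ball in volume $O(u^{1/4})$. So Lemma 7 gives $|\det S|\ge n^{-\omega/2}(1+|Z|)$ whp.

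Suppose $\Gamma>1$. Apply Lemma 6(2) to an eigenvector attaining $\|G\|$. Whp the first column of $GR_{q_1}$ has norm at least $\Gamma\sqrt n/\log n$. Apply Lemma 6(2) again, to this column normalised. Whp $|Z|\ge\Gamma/\log^2n$. ∎

### 4.4 Following the two eigenvalues

**Lemma 9.** *Let $\Gamma=n^\kappa$ with $\kappa>0$ fixed. Let $n^{-1/4-\beta}\le\eta\le\Gamma^{-5}$ and $\eta'=\eta\Gamma^2$. Let $A\in E(\eta^2)$ be tame. Obtain $A'$ by $O(1)$ separated switches from $\mathcal S(V,\eta)$ whose edges are very light at scale $3\eta'$. Suppose the compression $Y'$ of $X'=A'-\lambda$ to $V^\perp$ has $\|Y'^{-1}\|\le n\Gamma$. Then:*

1. *$X'$ has two eigenvalues of size $\prec\eta^2\Gamma/n$, and all others have size at least $1/(n\Gamma)$.*
2. *The invariant plane of these two has a basis $V'$ with $V'^TV'=n\,\mathrm{Id}$ and $\max_i|V'(i)-V(i)|\prec\eta\Gamma$.*
3. *The reverse switches lie in $\mathcal S(V',\eta')$, a set that depends only on $A'$ and $\eta'$.*

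*Proof.* Put $\alpha=R^TV$ and $\tilde V=V-Y'^{-1}RJ\alpha$. By (11), the entries of $\tilde V-V$ are $\prec\eta\Gamma$. Moreover
$$X'\tilde V=\tfrac1nV\big(\Theta+\alpha^TJ\alpha-\alpha^TJR^TY'^{-1}RJ\alpha\big),$$
so $|X'\tilde V|\prec\eta^2\Gamma/\sqrt n$. On $V^\perp$ we have $|X'u|\ge|u|/(n\Gamma)$. Part 1 follows by min–max.

By (11) for $X'$, the component of $\tilde V$ orthogonal to the invariant plane has entries $\prec\eta^2\Gamma^2$. Removing it and orthonormalising gives part 2.

The reverse switches are therefore $\eta'$-close. Each of their edges is $\eta'$-close to at most $\Delta_{3\eta'}/100+O(1)\le\Delta_{\eta'}$ edges. Finally, rotating $V'$ does not change $\mathcal S(V',\eta')$. ∎

By Lemma 6(1), the lightness hypothesis fails for only a proportion $O(n^{-5\beta})$ of $\mathcal S(V,\eta)$.

## 5. Level repulsion

Throughout, $\mathcal A$ is a tame set. The set $\mathcal A'$ consists of the graphs obtained from it by a suitable bounded number of separated switches, so it is also tame. We first bound clusters of eigenvalues, then isolate a close pair, and finally push the pair apart.

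**Lemma 10.** *For each $\delta\in(0,1)$ and all sufficiently small $\kappa>0$, the probability that $A\in\mathcal A$ and $X$ has more than $\delta/\kappa$ eigenvalues of size at most $n^{-1-\kappa}$ is at most $n^{-10}$.*

*Proof.* Put $t=n^{-\kappa}$, $k=\lceil200/\delta\rceil$ and $L=\lceil40/(k\kappa)\rceil$. For small $\kappa$ we have $k+2L\le\delta/\kappa$.

Suppose a tame graph has $k$ eigenvalues of $X$ in $[-t/n,t/n]$. Their eigenvectors form a frame $F$, and
$$\operatorname{Im}R_q^T(X-it/n)^{-1}R_q\succeq R_q^TFF^TR_q/(2t).$$
The switch $q$ multiplies $\det(X-it/n)$ by $\pm\det(J+R_q^T(X-it/n)^{-1}R_q)$. So it increases the modulus if $\sigma_{\min}(F^TR_q)\ge2\sqrt t$. By Proposition 3, the proportion of switches that do not increase it is at most
$$Ct^{(k-1)/2}+Cn^{-2c_1}/t\le t^{k/3}.$$

A switch changes the number of eigenvalues in an interval by at most two. Start from a graph with at least $k+2L$ such eigenvalues. At least half of the $(2N)^{2L}$ sequences of $L$ switches are separated and increase the modulus at every step. From any endpoint, at most $((2N)^2t^{k/3})^L$ of these sequences can be run backwards, since each backward step decreases the modulus. The probability is therefore at most $2t^{kL/3}\le n^{-10}$. ∎

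Let $\operatorname{Iso}(\Gamma)$ be the event that $X$ has at most two eigenvalues of size less than $1/(n\Gamma)$.

**Lemma 11.** *Let $\delta>0$, let $\kappa>0$ be sufficiently small, and put $\Gamma=n^\kappa$. For $n^{-1/2-2\beta}\le s\le\Gamma^{-10}$,*
$$\mathbb P(\mathcal A\cap E(s))\le n^\delta\,\mathbb P\big(\mathcal A'\cap E(s\Gamma^2)\cap\operatorname{Iso}(\Gamma)\big)+n^{-10}.$$

*Proof.* By Lemma 10, we may assume that $X$ has at most $m$ eigenvalues of size at most $\Gamma^{-1/10}/n$, for a fixed integer $1\le m\le\delta/(128\kappa)$.

Put $L=4m$ and $\eta=\sqrt s$. Sample $L$ independent pairs of switches from $\mathcal S(V,\eta)$. Whp they are separated and satisfy the lightness hypothesis of Lemma 9. Let $Y_j$ be the compression to $V^\perp$ after $j$ pairs. We claim that whp $\|Y_j^{-1}\|\le n\Gamma$ for some $j<L$.

Choose $z$ independently and uniformly with $|z|\le1/(n\Gamma)$. Each $Y_j$ has $\prec1$ eigenvalues nearby, so whp $\|(Y_j-z)^{-1}\|\le n\Gamma^2$ for all $j$.

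If no $j$ is as claimed, then $\|(Y_j-z)^{-1}\|\ge n\Gamma/2$ for all $j<L$. Applying Lemma 8 at each step gives, outside an event of probability $o(1)$,
$$\left|\frac{\det(Y_L-z)}{\det(Y_0-z)}\right|\ge\Gamma^{3.9m}.$$
This ratio equals $|\det(J+R^T(Y_0-z)^{-1}R)|$, a determinant of order $4L$. By (11), the matrix has entries $\prec\Gamma^2$, and differs by rank at most $m$ from one with entries $\prec\Gamma^{1/10}$. The ratio is thus $\prec\Gamma^{2m+4L/10}=\Gamma^{3.6m}$. This contradiction proves the claim.

So for each graph there is $j<L$ for which at least $c(n^2\eta^4)^{2j}$ tuples satisfy Lemma 9. They lead into $E(s\Gamma^2)\cap\operatorname{Iso}(\Gamma)$. By Lemma 9(3), each endpoint arises from at most $C(n^2\eta^4\Gamma^8)^{2j}$ of them. Double counting loses a factor $O(\Gamma^{16L})\le n^\delta$. ∎

**Lemma 12.** *Fix $0<\vartheta\le\zeta/10$ and put $\theta=n^{-\vartheta}$. Let $\Gamma=n^\kappa$, with $\kappa>0$ sufficiently small. There is an absolute constant $C$ such that, for $n^{-1/2-2\beta}\le s\le\theta^2$,*
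$$\mathbb P\big(\mathcal A\cap E(s)\cap\operatorname{Iso}(\Gamma)\big)\le\theta^3\Gamma^C\,\mathbb P\big(\mathcal A'\cap E(s\Gamma^C/\theta)\big).$$

*Proof.* Put $\eta=\sqrt{s/\theta}\le\sqrt\theta$. Let $G$ be the inverse of $X$ on $V^\perp$, so $\|G\|\le n\Gamma$.

*Forward count.* Consider separated pairs $q_1,q_2\in\mathcal S(V,\eta)$ whose edges are very light at scale $3\eta\Gamma^{12}$, and which satisfy
$$\sigma_{\min}(R_{q_i}^TV)\ge c\eta,\qquad |\det(J+R^TGR)|\ge\Gamma^{-1/2}.$$
By Lemmas 6 and 8 there are at least $cn^4\eta^8$ such pairs. The identity (10) and the bounds (11) give $\|Y'^{-1}\|\le n\Gamma^6$. So Lemma 9 applies with $\Gamma^6$ in place of $\Gamma$. In particular $A'\in E(\eta^2\Gamma^7)$.

*Equations for the reverse switches.* Fix such an $A'$ and a normalised basis $V'$ of its invariant plane. Put $\Theta'=V'^TX'V'$, and let $G'$ be the inverse of $X'$ on $V'^\perp$. From now on $R$ denotes the matrix of the reverse switches, so $X=X'+RJR^T$. Set
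$$S=J+R^TG'R,\qquad a=R^TV'/\eta,\qquad K=V'^TV/n,\qquad b=JR^TVK^{-1}/\eta .$$
Then $|S|,|a|\le\Gamma^C$, and $K$ is within $\eta\Gamma^C$ of an orthogonal matrix. Both $2\times2$ blocks of $b$ have singular values of order one.

The eigenvalue equation reads $X'V+\eta RbK=V\Theta/n$. Multiplying it by $V'^T$ and by $R^TG'$ gives
$$a^Tb=-\Theta'/\eta^2+O(\theta),\qquad Sb=a+O(s\Gamma^C). \tag{12}$$
For the second estimate we used (11), $G'V=G'(V-V'K)$ and $|V-V'K|\le\eta\Gamma^C\sqrt n$.

Next we bound $S^{-1}$. For a unit vector $y\in\mathbb R^4$, put $u=G'Ry$. Then
$$R^Tu=Sy-Jy,\qquad Xu=RJSy-\eta V'a^Ty/n .$$
Substitute the second identity into $u=GXu+VV^Tu/n$, and use (11) and $|R^TV|\le2\eta$. This gives $|R^Tu|\le\Gamma^C(|Sy|+\eta)$. Since $|Jy|=1$, the first identity yields $\|S^{-1}\|\le\Gamma^C$.

By (12), every reverse pair therefore satisfies
$$|S|,\ \|S^{-1}\|\le\Gamma^C,\qquad \sigma_{\min}(b_1^*),\ \sigma_{\min}(b_2^*)\ge c,\qquad |a^TS^{-1}a+\Theta'/\eta^2|\le\theta\Gamma^C, \tag{13}$$
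where $b_1^*,b_2^*$ are the blocks of $S^{-1}a$.

*Backward count.* Colour each switch in $\mathcal S(V',\eta\Gamma^{12})$ by its diagonal block of $S$ and its block of $a$, rounded to precision $\theta$. There are at most $(\Gamma^C/\theta)^7\le n^\zeta$ colours. Conditions (13) survive perturbations of size $O(\theta)$, with adjusted constants.

Fix the rounded data. As a function of the off-diagonal block $Z$, the symmetric matrix $a^TS^{-1}a$ has derivative
$$\dot Z\mapsto-\big(b_1^{*T}\dot Zb_2^*+b_2^{*T}\dot Z^Tb_1^*\big).$$
On the set (13), this map onto the three-dimensional space of symmetric matrices has a $3\times3$ minor bounded below.

Split the set according to that minor, and fix the remaining coordinate of $Z$. The resulting map is rational of bounded degree, so by Bézout's theorem each value has $O(1)$ nondegenerate preimages. The area formula bounds the volume of the set (13) by $\theta^3\Gamma^C$.

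By Lemma 7, applied to $A'$ and $V'$, at most $\theta^3\Gamma^Cn^4\eta^8$ reverse pairs satisfy (13). Comparing with the forward count proves the lemma. ∎

## 6. Proofs of the theorems

**Proof of Theorem 2.** We may assume $\delta\le\zeta$. Put $s_0=n^{-1/2-\delta}$, $\vartheta=\delta/20$ and $\theta=n^{-\vartheta}$. Choose $\delta'>0$ very small, and then $\kappa$ sufficiently small.

For $s_0\le s\le\theta^3$, Lemmas 11 and 12 together give
$$\mathbb P(\mathcal A\cap E(s))\le n^{\delta'}\Gamma^{C'}(s/s')^3\,\mathbb P(\mathcal A'\cap E(s'))+n^{-10},\qquad s'=s\Gamma^C/\theta,$$
where $\mathcal A'$ is again tame and $C,C'$ are absolute.

Start from $\mathcal A=\mathcal G_\lambda$ and $s=s_0$, and iterate until $s>\theta^3$. This takes at most $2/\vartheta$ rounds. Hence, uniformly in $\lambda\in I$,
$$\mathbb P(\mathcal G_\lambda\cap E(s_0))\le(n^{\delta'}\Gamma^{C'})^{2/\vartheta}\theta^{-9}s_0^3+O(n^{-10})\le n^\delta s_0^3 .$$

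Take a grid in $I$ of spacing at most $s_0/n$, with $O(n/s_0)$ points. If two eigenvalues in $I$ differ by less than $s_0/n$, then $E(s_0)$ holds at some grid point. Whp the graph is good and lies in $\mathcal G_\lambda$ for every grid point $\lambda$. The remaining probability is
$$O(n^{1+\delta}s_0^2)=O(n^{-\delta}).$$
Contiguity (A) transfers the conclusion to the uniform model. ∎

**Proof of Theorem 1.** Apply Theorem 2 with $I=\{x:x^2\le4(d-1)-\frac12\}$. By (B), whp the eigenvalue $d$ is simple, and all others satisfy $x^2\le4(d-1)+\frac12$. So whp every multiple eigenvalue $\mu$ satisfies
$$|\mu^2-4(d-1)|\le\tfrac12 .$$

The characteristic polynomial has integer coefficients, so every Galois conjugate of $\mu$ is also a multiple eigenvalue. The norm of the algebraic integer $\mu^2-4(d-1)$ is then an integer of absolute value less than one. Hence $\mu=\pm2\sqrt{d-1}$.

In the GOE edge limit, the $j$-th point has a continuous distribution and tends to $-\infty$ as $j\to\infty$. So by (B), whp neither $2\sqrt{d-1}$ nor $-2\sqrt{d-1}$ is an eigenvalue. ∎

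## References

[BS] Á. Backhausz, B. Szegedy, *On the almost eigenvectors of random regular graphs*, Ann. Probab. 47 (2019).

[EM] R. Eldan, D. Mikulincer, *Stability of the Shannon–Stam inequality via the Föllmer process*, Probab. Theory Related Fields 177 (2020).

[FTW] R. Feng, G. Tian, D. Wei, *Small gaps of GOE*, Geom. Funct. Anal. 29 (2019).

[HH] Y. He, J. Huang, *The oriented Kesten–McKay law for random regular digraphs*, arXiv:2609.05297.

[HHW] Y. He, J. Huang, X. Wang, *Bulk universality of random regular graphs*, arXiv:2610.08127.

[HMY] J. Huang, T. McKenzie, H.-T. Yau, *Ramanujan property and edge universality of random regular graphs*, arXiv:2412.20263.

[Hu] J. Huang, *Invertibility of adjacency matrices for random d-regular graphs*, Duke Math. J. 170 (2021).

[HY] J. Huang, H.-T. Yau, *Spectrum of random d-regular graphs up to the edge*, Comm. Pure Appl. Math. 77 (2024).

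[LL] P. Lopatto, K. Luh, *Tail bounds for gaps between eigenvalues of sparse random matrices*, arXiv:1901.05948.

[LV] K. Luh, V. Vu, *Sparse random matrices have simple spectrum*, arXiv:1802.03662.

[Me] A. Mészáros, *The distribution of sandpile groups of random regular graphs*, Trans. Amer. Math. Soc. 373 (2020).

[NP] H. H. Nguyen, A. Pan, *A note on the singularity probability of random directed d-regular graphs*, arXiv:2308.06461.

[O] OpenAI, *GOE bulk universality for fixed-degree random regular graphs*, preprint, September 2026, github.com/openai/math.

[TV] T. Tao, V. Vu, *Random matrices have simple spectrum*, Combinatorica 37 (2017).

[W] N. C. Wormald, *Models of random regular graphs*, in Surveys in Combinatorics 1999, Cambridge Univ. Press.
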